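\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\mn}{\wedge}
\newcommand{\mx}{\vee}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pl}[1]{\left[#1\right]_+}
\newcommand{\nrm}[1]{\left\Vert #1\right\Vert}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}

\title{An Approximation Scheme for\\ Stochastic Minimum-Norm Load Balancing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If $n$ jobs with independent random sizes are assigned to $m$ identical
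machines before the sizes are revealed, the loads form a random vector $Y$.
Stochastic minimum-norm load balancing asks for an assignment that minimizes
$\E f(Y)$, where $f$ is a given monotone symmetric norm. For general norms and
distributions, the best published approximation ratio we know of is
$O(\log\log m/\log\log\log m)$, which leaves open whether a constant ratio is
attainable.

We give a polynomial-time approximation scheme. More strongly, we compute,
without knowing $f$, a polynomial-size list of assignments that contains a
$(1+\eps)$-approximation for every monotone symmetric norm. The method comes
from the local Glivenko-Cantelli bounds of Cohen and Kontorovich, in which the
precision demanded of a coordinate depends on its rank rather than on the
dimension. The proof also yields a dimension-free comparison theorem for
expected norms of random vectors with independent coordinates.
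\end{abstract}

\section{Introduction}

Spreading jobs evenly over identical machines is one of the oldest problems in
approximation algorithms. When the job sizes are known, it can be solved to any
fixed accuracy in polynomial time, whether evenness is measured by the largest
load \citep{HS87} or by an arbitrary monotone symmetric norm \citep{IS21}.
We consider the version, introduced for general norms by \citet{IS20}, in which
the sizes are random.

There are $m$ identical machines and $n$ jobs, whose sizes $X_1,\dots,X_n$ are
independent and nonnegative. Each $X_j$ is given by a finite list of rational
values and probabilities. An \emph{assignment} is a partition
$\sigma=(S_1,\dots,S_m)$ of the jobs, chosen before any size is observed.
Write $Y_S=\sum_{j\in S}X_j$ and $Y^\sigma=(Y_{S_1},\dots,Y_{S_m})$.
The quantity to be minimized is
\begin{equation}\label{eq:cost}
\cost_f(\sigma):=\E f(Y^\sigma).
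\end{equation}
Here $f$ is a \emph{monotone symmetric norm} on $\R^m$: it is invariant under
permutations of the coordinates, and $f(y)\le f(y')$ when $0\le y\le y'$.
It is given by a value oracle. We always normalize $f(1,0,\dots,0)=1$, so that
$\nrm{y}_\infty\le f(y)\le\nrm{y}_1$ for $y\ge0$.

The problem contains deterministic makespan minimization, which is strongly
NP-hard, so a running time polynomial in $1/\eps$ is not to be expected.
We may assume $2\le m\le n$: for $m>n$, giving each job its own machine is
optimal by Lemma~\ref{lem:norms}(a). We also assume $\sum_j\E X_j>0$.

What distinguishes a general norm from the makespan is the number of relevant
scales. The expected makespan depends on the loads mainly near one threshold.
A general norm can be sensitive, all at once, to the largest load, to the sum
of the two largest, of the four largest, and so on. A random job may be
negligible at some of these $\log m$ scales and decisive at others, so it
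behaves like a vector with $\log m$ coordinates. The question we address is
whether this growing dimension must appear in the approximation ratio.
We show that it need not.

\paragraph{Notation.}
We write $[k]=\{1,\dots,k\}$, $s\mn t=\min\{s,t\}$, $s\mx t=\max\{s,t\}$ and
$\pl{s}=s\mx0$; these operations act on vectors coordinatewise.
The indicator vector of $S\subseteq[n]$ is $\one_S$, and $\E[Y;A]$ is the
expectation of $Y$ on the event $A$. The input has length $N$.
Logarithms are natural. The letter $C$ and the symbol $O(\cdot)$ stand for
absolute constants, not necessarily the same at each occurrence.
We call $\eps$ \emph{small} if $1/\eps$ is an integer exceeding a suitable
absolute constant. The \emph{thresholds} are the numbers
\[
t_k=T(1+\eps)^{-k},\quad k=0,1,2,\dots,\qquad\text{where }T=1/\eps .
\]
For a nonnegative random vector $Y$ we put
$\Phi_Y(t)=\sum_i\E\pl{Y_i-t}$.

\section{Main results}

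Our first result is the approximation scheme.

\begin{theorem}[Approximation scheme]\label{thm:ptas}
There is a randomized algorithm that, given $\eps\in(0,1)$, an instance and a
monotone symmetric norm $f$, returns with probability at least $0.99$ an
assignment $\sigma$ with
\[
\cost_f(\sigma)\le(1+\eps)\min_{\sigma^*}\cost_f(\sigma^*).
\]
It uses $m^{g(\eps)}N^{C}$ time and oracle calls, where
$g(\eps)=\exp((2/\eps)^{C})$.
\end{theorem}

The norm and the random bits are used only to compare candidates.
The candidates themselves are supplied by the next theorem.

\begin{theorem}[One list for all norms]\label{thm:list}
Given $\eps\in(0,1)$ and an instance, one can compute deterministically, in
time $m^{g(\eps)}N^C$, a list of at most $m^{g(\eps)}$ assignments with the
following property. For every assignment $\sigma^*$, the list contains a
$\sigma$ such that
\[
\cost_f(\sigma)\le(1+\eps)\cost_f(\sigma^*)
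\qquad\text{for all monotone symmetric norms }f.
\]
\end{theorem}

A list of length one would not do, even for deterministic jobs
\citep{AAWY97}. For sizes $13,9,9,6,6,6$ on three machines, only the loads
$(18,18,13)$ minimize the makespan, while $(19,15,15)$ has smaller Euclidean
norm.

Two tools lie behind Theorem~\ref{thm:list}. The first identifies statistics
that determine \eqref{eq:cost} up to a factor close to $1$. The accuracy it
requires does not depend on $m$.

\begin{theorem}[Dimension-free comparison]\label{thm:compare}
Let $\eps$ be small and $\kappa=\eps^{40}$. Let each of $Y,Y'$ be a random
vector in $\R^m$ with independent, nonnegative, integrable coordinates, and
let $\E\nrm{Y}_\infty\le1$. Suppose that, for all $k\ge0$ and $i\in[m]$,
\begin{align}
|\E(Y'_i\mn t_k)-\E(Y_i\mn t_k)|&\le\kappa,\label{eq:local}\\
|\Phi_{Y'}(t_k)-\Phi_Y(t_k)|&\le\kappa\,(1+\Phi_Y(t_{k+1})).\label{eq:global}
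\end{align}
Then $\E f(Y')\le(1+C\eps)\,\E f(Y)+C\eps$ for every monotone symmetric
norm $f$.
\end{theorem}

The second tool describes the tail of one machine by linear constraints.
A \emph{template} consists of job sets $J_0,J_1,\dots,J_h\subseteq[n]$, an
integer $d\ge1$, and at most $d$ constraints on a vector $y\in[0,1]^{J_0}$.
Each constraint confines a linear form in $y$ to a closed, possibly unbounded,
interval. We call $J_1,\dots,J_h$ the \emph{slots}.

A set $S$ \emph{fits} the template if it is the disjoint union of $h$ distinct
jobs $j_1\in J_1,\dots,j_h\in J_h$ and a set $R\subseteq J_0$ such that
$\one_R$ satisfies the constraints. It \emph{nearly fits} if, instead,
$\one_R$ differs in at most $4d$ coordinates from some $y$ that satisfies them.
A \emph{filling} is a vector $y+z_1+\dots+z_h\in\R^n$, where $y$ satisfies the
constraints and $z_b$ is a probability vector supported on $J_b$.

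A \emph{view} is a map $x\mapsto(x\mn s)/M$ with rational $0<s\le M$.
Once a view is fixed, we write $U_S=\sum_{j\in S}(X_j\mn s)/M$.

\begin{lemma}[Templates determine tails]\label{lem:template}
Let $1/\alpha\ge100$ be an integer, let $0<\eta\le1/3$ be rational, and let at
most $1/\alpha$ views be given. There is a family of at most
$(\alpha^{-1}\log(1/\eta))^{\alpha^{-50}}$ templates, each with
$d=\alpha^{-3}$ and $h\le\alpha^{-23}$, such that:
\begin{enumerate}
\item[\textup{(a)}] every $S$ with $\E U_S\le1$ in all the views fits some
template;
\item[\textup{(b)}] if $S$ and $S'$ nearly fit the same template, then in
every view
\[
\P(U_{S'}>x)\le\ee^{12\alpha}\,\P(U_S>x-12\alpha)+\eta,\qquad x\le1.
\]
\end{enumerate}
The family can be constructed in time polynomial in the above bound on its
size and in the length of the data.
\end{lemma}

The point of the lemma is that the number of templates is only polylogarithmic
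in $1/\eta$.

\paragraph{Remark.}
The machines must be identical for our argument, because it relies on a part
of $\Phi_{Y^\sigma}$ being the same for all $\sigma$. We have not optimized
any exponent, and the algorithm is not practical. We do not know whether the
factor $m^{g(\eps)}$ in Theorem~\ref{thm:ptas} can be replaced by a function of
$\eps$ alone.

\section{Discussion and comparisons with known results}

\paragraph{Discussion.}
\citet{CK23} bound the largest deviation among infinitely many empirical
Bernoulli means; sharp non-asymptotic bounds were later found by \citet{BV24}.
The idea is to sort the coordinates and allow the $j$th a failure probability
of order $j^{-2}$. The logarithm of the dimension is then replaced by
$\log(j+1)$. Cohen and Kontorovich treat typical fluctuations and rare
successes separately, and in their lower bounds they group the coordinates
into blocks of doubly exponential length. We use these ideas, though none of
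their theorems.

For us, precision by rank is a way of rounding. A linear program that chooses
how many machines receive each description can be rounded by taking integer
parts, which leaves at most one machine per description unaccounted for.
We describe the leftover machines more coarsely and repeat, with errors
$2^{-2^\ell}$ for decreasing $\ell$. Suppose that there are only
$\eta^{-o(1)}$ descriptions of error $\eta$. If the machines are then sorted by
decreasing error, the errors decay faster than any power of the rank, and
their sum is small for every $m$. This is inequality \eqref{eq:rank} below.

The obstacle is that a load has far too many distinguishable tail functions
at error $\eta$. Two facts remove it. First, the contribution of single large
jobs to $\Phi_{Y^\sigma}(t)$ does not depend on $\sigma$, so it need not be
described. Second, the remainder requires two separate large contributions on
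one machine, and is controlled by the square of a tail probability.
It therefore matters only near thresholds at which the tail falls to a power
of its earlier value. Between a constant and $\eta$, this happens
$O(\log\log(1/\eta))$ times. Lemma~\ref{lem:template} handles these few
thresholds, by exponential tilting for small summands and by Poisson
approximation for large ones.

\paragraph{Comparisons.}
For the expected makespan, \citet{KRT00} obtained a constant ratio on
identical machines, and \citet{GKNS21} on unrelated machines.
\citet{Mol19} obtained a constant for $\ell_p$ norms. Approximation schemes for
the makespan were given by \citet{GI99} for exponential sizes and by
\citet{DKLN20} for Poisson sizes.

The closest work is that of Ibrahimpur and Swamy. On unrelated machines,
\citet{IS20} achieve $O(\log m/\log\log m)$ in general. They achieve a constant
when the jobs are weighted Bernoulli variables or the norm is the sum of the
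$k$ largest loads. \citet{IS21} give an approximation scheme for all norms with
Poisson jobs on identical machines. For arbitrary jobs on identical machines,
\citet{IS22} reduce the problem to vector scheduling in dimension $O(\log m)$.
This gives the ratio $O(\log\log m)$, or $O(\log\log m/\log\log\log m)$ with
the rounding of \citet{HS19}. Theorem~\ref{thm:ptas} replaces these ratios by
$1+\eps$. Their guarantee is met by a single assignment for all norms, and in
that respect Theorem~\ref{thm:list} does not supersede it.
Theorem~\ref{thm:compare} may be compared with the result of \citet{IS20} that
$\E f(Y)$ is within a constant factor of the norm of the vector of expected
order statistics.

Several of our ingredients are standard. Logarithmic moment generating
functions as job sizes, and the separate accounting of very large values, are
used by \citet{KRT00}. \citet{LY13} combine a few individually described jobs
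with a compound Poisson approximation of the rest; their error is additive,
whereas Lemma~\ref{lem:template} needs a relative one. Enumerating large jobs
and placing small ones by linear programming is the usual approach to vector
scheduling \citep{CK04}. Guessing a monotone profile in place of the norm
follows \citet{CS19}. Lemma~\ref{lem:round} is an iterated rounding argument in
the manner of \citet{BF81} and \citet{LST90}.

\section{Proofs and proof sketches}

\subsection{Proof sketch for Lemma~\ref{lem:template}}

Round the large values of each job to a bounded number of classes. For each
class, put into slots the jobs most likely to take a value in that class.
Describe the remaining jobs by their total probability of each class, and by
the moment generating function of their small values at a few points.
These data give an upper bound on the tail, through Poisson domination and
Chernoff's inequality. The matching lower bound rests on the fact that a
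bounded number of large values already decides the event $\{U_S>x\}$.
The complete proof is in Appendix~\ref{app:template}.

\subsection{Proof of Theorem~\ref{thm:compare}}

\paragraph{Truncation and discretization.}
Markov's inequality and Lemma~\ref{lem:norms}(b), applied to the
$\ell_\infty$ norm at $t_1\ge2$, give $\Phi_Y(t_1)\le2$.
Hence $|\Phi_{Y'}(T)-\Phi_Y(T)|\le3\kappa$. Applying Lemma~\ref{lem:norms}(b)
at $T$, we see that it suffices to compare $\E f(Y'\mn T)$ with
$\E f(Y\mn T)$.

Round each nonzero $Y_i\mn T$ to one of the two neighboring thresholds,
independently and without bias, and call the resulting vector $Z$.
Define $Z'$ in the same way. Rounding changes $f$ by a factor of at most
$1+\eps$ in either direction, so it suffices to compare $\E f(Z')$ with
$\E f(Z)$. Since $y\mapsto y\mn t_k$ is linear between thresholds,
$\E(Z_i\mn t_k)=\E(Y_i\mn t_k)$. Put
\[
\Psi(t)=\sum_i\pl{Z_i-t},\qquad
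\psi_k=\E\Psi(t_k)=\Phi_Y(t_k)-\Phi_Y(T),
\]
with primes for $Z'$. By \eqref{eq:global},
\begin{equation}\label{eq:psi}
|\psi'_k-\psi_k|\le6\kappa(1+\psi_{k+1}).
\end{equation}
Let $r\ge0$ be the least index with $t_r\le\eps^4$ or $\psi_{r+2}>\eps^{-5}$.
Then $r\le\eps^{-2}$, $t_r\ge\eps^4/2$ and $\psi_{r+1}\le\eps^{-5}$.
For $r=0$ the last inequality holds because $\psi_1\le2$.

\paragraph{Coordinates above $t_r$.}
Let $q_i=(\P(Z_i=t_k))_{0\le k<r}$. For $k<r$ we have
$t_k-t_{k+1}\ge\eps^5/2$ and
\[
\P(Z_i\ge t_k)=\frac{\E(Z_i\mn t_k)-\E(Z_i\mn t_{k+1})}{t_k-t_{k+1}},
\qquad
\sum_i\P(Z_i\ge t_k)=\frac{\psi_{k+1}-\psi_k}{t_k-t_{k+1}}.
\]
Together with \eqref{eq:local} and \eqref{eq:psi}, this gives
\begin{gather*}
\nrm{q_i-q_i'}_1\le C\kappa\eps^{-7},\qquad
\Big\Vert\sum_i(q_i-q'_i)\Big\Vert_1\le C\kappa\eps^{-12},\\
\sum_i(\nrm{q_i}_1+\nrm{q'_i}_1)\le C\eps^{-10}.
\end{gather*}
We couple the vectors that count how many coordinates of $Z$, and of $Z'$,
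equal each of $t_0,\dots,t_{r-1}$. At most $C\eps^{-25}$ indices have
$\nrm{q_i}_1>\eps^{15}$. Their contributions can be made equal one by one,
with total failure probability $C\kappa\eps^{-32}$.

For the other indices, use the coupling of \citet{LeCam60}: the contribution of
index $i$ is within total variation distance $\nrm{q_i}_1^2$ of a vector of
independent Poisson variables with means $q_i$. These distances sum to
$O(\eps^5)$, for $Z$ and for $Z'$. The two resulting Poisson vectors have
means within $C\kappa\eps^{-32}$ in $\ell_1$, and this bounds their total
variation distance. Hence we can couple $Z$ and $Z'$ so that, with probability
$1-O(\eps^5)$,
\begin{equation}\label{eq:top}
\Psi'(t)=\Psi(t)\qquad\text{for all }t\ge t_r.
\end{equation}

\paragraph{The remaining coordinates.}
We claim that, with probability $1-O(\eps^5)$,
\begin{equation}\label{eq:allk}
\Psi'(t_k)\le(1+C\eps)\Psi(t_{k+1})+C\eps\qquad\text{for all }k\ge0.
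\end{equation}
For $k\le r$ this follows from \eqref{eq:top}. For $k>r$ there are two cases.

Suppose that $\psi_{r+2}>\eps^{-5}$, so that $\psi_{k+1}>\eps^{-5}$ for all
$k>r$. Lemma~\ref{lem:maximal} with $u=T$, and \eqref{eq:psi}, give
$\Psi'(t_k)\le(1+4\eps)\psi_{k+1}$ and
$\Psi(t_{k+1})\ge(1-3\eps)\psi_{k+1}$ for all these $k$ at once.

Otherwise $u:=t_r\le\eps^4$. For $t\le u$ put
$\Psi_u(t)=\Psi(t)-\Psi(u)=\sum_i\pl{(Z_i\mn u)-t}$. By \eqref{eq:psi},
\[
\E\Psi'_u(t_k)\le\psi_k-\psi_r+12\kappa(1+\psi_{k+1})
\le(1+12\kappa)\,\E\Psi_u(t_{k+1})+12\kappa(1+\eps^{-5}).
\]
Lemma~\ref{lem:maximal}, applied to $Z\mn u$ and $Z'\mn u$, now gives
$\Psi'_u(t_k)\le(1+C\eps)\Psi_u(t_{k+1})+C\eps$ for all $k>r$.
Adding $\Psi'(u)=\Psi(u)$ proves \eqref{eq:allk}.

\paragraph{Conclusion.}
By monotonicity, \eqref{eq:allk} implies that, for some $a=1+O(\eps)$ and all
$t>0$,
\[
\Psi'(t)\le a\Psi(t/a)+C\eps=\sum_i\pl{aZ_i-t}+C\eps.
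\]
Lemma~\ref{lem:norms}(a) gives $f(Z')\le af(Z)+C\eps$ outside an event of
probability at most $\eps^4$. By Cauchy--Schwarz and
Lemma~\ref{lem:norms}(c), that event contributes at most
$\eps^2(\E f(Z')+T)$ to $\E f(Z')$. Therefore
$(1-\eps^2)\E f(Z')\le a\,\E f(Z)+C\eps$.
\qed

\subsection{Proof of Theorem~\ref{thm:list}}\label{sec:list}

It suffices to obtain the factor $1+C\eps$ for small $\eps$.
Put $\zeta=\eps^{90}$ and $\cT=\{t_k:t_k>\zeta/m\}$.
Fix $\sigma^*=(S_1^*,\dots,S_m^*)$, and write $Y^*=Y^{\sigma^*}$ and
$\Phi^*=\Phi_{Y^*}$. To \emph{guess} a quantity means to try all its possible
values. Each combination of guesses adds at most one assignment to the list,
and we analyze the correct combination.

\paragraph{Normalization.}
The number $\E\nrm{Y^*}_\infty$ lies between $m^{-1}\sum_j\E X_j$ and
$\sum_j\E X_j$. Guess it within a factor of $2$, and rescale so that it lies
in $[1/2,1]$. Then $\cost_f(\sigma^*)\ge1/2$, so an additive error $O(\eps)$ is
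acceptable. Round all sizes down to multiples of $\eps/n$, which changes every
cost by at most $\eps$. Now, for any $S$ and rational $s\le T$, the sum
$\sum_{j\in S}(X_j\mn s)$ takes polynomially many values, and its law can be
computed exactly by successive convolution.

\paragraph{Removing the contribution of single jobs.}
For a job set $S$ and $t>0$, define
\begin{gather*}
V_S^t=\sum_{j\in S}\big(X_j\mn(1-\zeta)t\big),\qquad
e_S(t)=\E\pl{V_S^t-t},\\
\omega_S(t)=\E[Y_S;\,Y_S>(1-\zeta)t],\qquad \chi_S(t)=\E(Y_S\mn t).
\end{gather*}
We shall approximate $e_S$ with an error of order $\zeta\omega_S$.
Note that $e_S\le\omega_S\le\E Y_S$. Pointwise,
\[
\sum_{j\in S}\pl{X_j-t}+\pl{V_S^t-t}\le\pl{Y_S-t}
\le\sum_{j\in S}\pl{X_j-(1-\zeta)t}+\pl{V_S^t-t}.
\]
The right inequality follows from
$Y_S=\sum_{j\in S}\pl{X_j-(1-\zeta)t}+V_S^t$. The left one becomes an equality
when $V_S^t$ is replaced by the larger sum $\sum_{j\in S}(X_j\mn t)$.

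Put $\Phi_X(t)=\sum_{j=1}^n\E\pl{X_j-t}$ and
$\Omega(t)=\sum_i\omega_{S_i^*}(t)$. Summing over the machines of
\emph{any} assignment $\sigma=(S_1,\dots,S_m)$, we obtain
\begin{equation}\label{eq:split}
0\le\Phi_{Y^\sigma}(t)-\Phi_X(t)-\sum_ie_{S_i}(t)
\le\zeta t\sum_{j=1}^n\P(X_j>(1-\zeta)t)\le2\zeta\,\Omega(t).
\end{equation}
Moreover, $y>(1-\zeta)t_k$ implies $y-t_{k+1}\ge\eps y/3$, so
\begin{equation}\label{eq:Omega}
\Omega(t_k)\le3\eps^{-1}\Phi^*(t_{k+1}).
\end{equation}

The next lemma, proved in Appendix~\ref{app:poly}, describes $e_S$ at all
thresholds. We regard $e_S$, $\omega_S$ and $\chi_S$ as vectors in $\R^\cT$.

\begin{lemma}[All thresholds at once]\label{lem:poly}
There is an absolute constant $C_0$ such that the following holds.
For every integer $\ell\ge\ell_0:=\zeta^{-2}$ one can construct, in time
$\exp(\ell^C)N^C$, a family $\cP_\ell$ of at most $\exp(\ell^{102})$ polytopes
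$P\subset\R^n\times\R^\cT\times\R^\cT$. Each is the projection of an explicit
bounded polyhedron and comes with a vector $\chi_P\in\R^\cT$.
\begin{enumerate}
\item[\textup{(a)}] If $\E Y_S\le1$, then some $P\in\cP_\ell$ satisfies
$\nrm{\chi_P-\chi_S}_\infty\le\zeta$ and contains
\[
w_S:=(\one_S,\ e_S-C_0\zeta\omega_S,\ e_S+C_0\zeta\omega_S).
\]
\item[\textup{(b)}] Given points $(\varphi_i,E_i^-,E_i^+)\in P_i$, where
$P_i\in\cP_{\ell_i}$ and $\sum_{i=1}^m\varphi_i=\one_{[n]}$, one can find in
polynomial time an assignment such that, for every $i$,
\[
\nrm{\chi_{S_i}-\chi_{P_i}}_\infty\le\zeta,\qquad
E_i^--2^{-2^{\ell_i}}\le e_{S_i}\le E_i^++2^{-2^{\ell_i}}.
\]
\end{enumerate}
\end{lemma}

\paragraph{The linear program.}
Let $L\ge\ell_0$ be the least integer with $m2^{-2^L}\le\zeta$.
A \emph{chain of level $\ell$} is a sequence $(P_{\ell_0},\dots,P_\ell)$ with
$P_{\ell'}\in\cP_{\ell'}$ and
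$\Vert\chi_{P_{\ell'}}-\chi_{P_{\ell_0}}\Vert_\infty\le2\zeta$ for all
$\ell'$. Its \emph{root} is $P_{\ell_0}$. For a chain $c$, let $P(c)$ be the
intersection of its members. There are at most $\exp(\ell^{103})$ chains of
level $\ell$. By Lemma~\ref{lem:poly}(a), each $S_i^*$ has a chain $c_i^*$ of
level $L$ with $w_{S_i^*}\in P(c_i^*)$, whose members $P$ all satisfy
$\Vert\chi_P-\chi_{S_i^*}\Vert_\infty\le\zeta$.

For each $P\in\cP_{\ell_0}$, guess the number $m_P$ of indices $i$ such that
$c_i^*$ has root $P$. There are at most $(m+1)^{\exp(\ell_0^{102})}$ choices.
For $0\le k\le|\cT|$, guess the least power $F_k$ of $1+\zeta$ with
$F_k\ge1+\Phi^*(t_k)$. Since $\Phi^*\le m$, this is a nondecreasing sequence
whose length and number of possible values are $O(\zeta^{-1}\log m)$.
It therefore has $m^{O(1/\zeta)}$ choices.

For each chain $c$ of level $L$ with $P(c)\ne\emptyset$, we seek a number
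$x_c\ge0$ and a point $w_c\in x_cP(c)$. We require that the $x_c$ with root $P$
sum to $m_P$, and that $\sum_cw_c=(\one_{[n]},E^-,E^+)$, where
\begin{equation}\label{eq:lp}
|1+\Phi_X(t_k)+E^\pm(t_k)-F_k|\le\sqrt\zeta\,F_{k+1},\qquad t_k\in\cT.
\end{equation}
This is a linear program: multiply the right-hand sides of the inequalities
describing each member of $c$ by $x_c$. It is feasible. Indeed, let $x_c$ count
the indices $i$ with $c_i^*=c$, and let $w_c$ be the sum of the corresponding
$w_{S_i^*}$. By \eqref{eq:split} and \eqref{eq:Omega}, the left side of
\eqref{eq:lp} is then $O(\zeta/\eps)F_{k+1}$.

\paragraph{Rounding by rank.}
Take any solution. Give each chain $c$ with $x_c>0$ the weight $x_c$ and the
point $w_c/x_c$. For $\ell=L,L-1,\dots,\ell_0$, do the following.
For each chain of level $\ell$ with weight $x$, open $\lfloor x\rfloor$
machines carrying that chain and its point. If $\ell>\ell_0$, pass the
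remaining weight to the chain obtained by deleting the last member.
A chain of level $\ell-1$ gets the sum of the weights passed to it, and the
weighted average of the corresponding points.

By convexity, the point of every chain $c$ lies in $P(c)$. The weights at
level $\ell_0$ are integers, because the $m_P$ are. Thus we open exactly $m$
machines, $m_P$ of them with root $P$, and their points sum to
$(\one_{[n]},E^-,E^+)$.

Let $\ell_i$ be the level of machine $i$. Each chain passes on a weight less
than $1$. So the number of machines of level $\ell<L$ is at most the number of
chains of level $\ell+1$, and
\begin{equation}\label{eq:rank}
\sum_{i=1}^m2^{-2^{\ell_i}}
\le m2^{-2^L}+\sum_{\ell\ge\ell_0}\exp\big((\ell+1)^{103}\big)2^{-2^\ell}
\le2\zeta.
\end{equation}
Apply Lemma~\ref{lem:poly}(b), using the last member of each machine's chain,
and add the resulting $\sigma=(S_1,\dots,S_m)$ to the list.

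\paragraph{Analysis.}
Number the machines so that the chain of machine $i$ has the same root as
$c_i^*$. Then $\Vert\chi_{S_i}-\chi_{S_i^*}\Vert_\infty\le4\zeta$.
By \eqref{eq:rank}, $E^--2\zeta\le\sum_ie_{S_i}\le E^++2\zeta$.
Combining this with \eqref{eq:split}, \eqref{eq:Omega} and \eqref{eq:lp} gives
\[
|\Phi_{Y^\sigma}(t_k)-\Phi^*(t_k)|\le2\sqrt\zeta\,(1+\Phi^*(t_{k+1})),
\qquad t_k\in\cT.
\]
So \eqref{eq:local} and \eqref{eq:global} hold on $\cT$, with $Y=Y^*$ and
$Y'=Y^\sigma$. For $t_k\le\zeta/m$, condition \eqref{eq:local} is immediate.
So is \eqref{eq:global}, since both functions then lie within $mt_k\le\zeta$
of $\sum_j\E X_j$. Theorem~\ref{thm:compare} now gives the required bound for
all $f$.

Finally, $L\le\ell_0+O(\log\log(3m))$, so
$\exp(L^C)\le m\exp(\eps^{-O(1)})$. Together with the count of the guesses,
this gives the stated running time and list size.
\qed

\subsection{Proof of Theorem~\ref{thm:ptas}}

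It remains to estimate the costs of the assignments in the list.
Let $W=\sum_j\E X_j$, and let $\tilde\P$ have density $W^{-1}\sum_jX_j$ with
respect to $\P$. To sample from $\tilde\P$, choose $j$ with probability
$\E X_j/W$, draw $X_j$ from its size-biased law, and draw the other jobs from
their own laws. Since $\nrm{Y^\sigma}_1=\sum_jX_j$,
\[
\cost_f(\sigma)=W\,\tilde\E\,\frac{f(Y^\sigma)}{\nrm{Y^\sigma}_1}.
\]
The ratio lies in $[1/m,1]$. By Hoeffding's inequality,
$O(m^2\eps^{-2}g(\eps)\log m)$ samples estimate all the costs within a factor
$1\pm\eps$, with probability at least $0.99$. Return the assignment with the
least estimate, and rescale $\eps$.
\qed

\begin{thebibliography}{99}

\bibitem[Alon et~al.(1997)]{AAWY97}
N.~Alon, Y.~Azar, G.~Woeginger and T.~Yadid.
Approximation schemes for scheduling. In \emph{SODA}, 1997.

\bibitem[Beck and Fiala(1981)]{BF81}
J.~Beck and T.~Fiala. ``Integer-making'' theorems.
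\emph{Discrete Applied Mathematics}, 3, 1981.

\bibitem[Blanchard and Vor\'a\v{c}ek(2024)]{BV24}
M.~Blanchard and V.~Vor\'a\v{c}ek.
Tight bounds for local Glivenko-Cantelli. In \emph{ALT}, 2024.

\bibitem[Boucheron et~al.(2013)]{BLM13}
S.~Boucheron, G.~Lugosi and P.~Massart.
\emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem[Chakrabarty and Swamy(2019)]{CS19}
D.~Chakrabarty and C.~Swamy. Approximation algorithms for minimum norm and
ordered optimization problems. In \emph{STOC}, 2019.

\bibitem[Chekuri and Khanna(2004)]{CK04}
C.~Chekuri and S.~Khanna. On multidimensional packing problems.
\emph{SIAM Journal on Computing}, 33, 2004.

\bibitem[Cohen and Kontorovich(2023)]{CK23}
D.~Cohen and A.~Kontorovich. Local Glivenko-Cantelli. In \emph{COLT}, 2023.

\bibitem[De et~al.(2020)]{DKLN20}
A.~De, S.~Khanna, H.~Li and H.~Nikpey. An efficient PTAS for stochastic load
balancing with Poisson jobs. In \emph{ICALP}, 2020. arXiv:2006.12670.

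\bibitem[Goel and Indyk(1999)]{GI99}
A.~Goel and P.~Indyk. Stochastic load balancing and related problems.
In \emph{FOCS}, 1999.

\bibitem[Gupta et~al.(2021)]{GKNS21}
A.~Gupta, A.~Kumar, V.~Nagarajan and X.~Shen. Stochastic load balancing on
unrelated machines. \emph{Mathematics of Operations Research}, 46, 2021.
arXiv:1904.07271.

\bibitem[Harris and Srinivasan(2019)]{HS19}
D.~Harris and A.~Srinivasan. The Moser--Tardos framework with partial
resampling. \emph{Journal of the ACM}, 66, 2019.

\bibitem[Hochbaum and Shmoys(1987)]{HS87}
D.~Hochbaum and D.~Shmoys. Using dual approximation algorithms for scheduling
problems: theoretical and practical results.
\emph{Journal of the ACM}, 34, 1987.

\bibitem[Hoffmann-J{\o}rgensen(1974)]{HJ74}
J.~Hoffmann-J{\o}rgensen. Sums of independent Banach space valued random
variables. \emph{Studia Mathematica}, 52, 1974.

\bibitem[Ibrahimpur and Swamy(2020)]{IS20}
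S.~Ibrahimpur and C.~Swamy. Approximation algorithms for stochastic
minimum-norm combinatorial optimization. In \emph{FOCS}, 2020.

\bibitem[Ibrahimpur and Swamy(2021)]{IS21}
S.~Ibrahimpur and C.~Swamy. Minimum-norm load balancing is (almost) as easy as
minimizing makespan. In \emph{ICALP}, 2021.

\bibitem[Ibrahimpur and Swamy(2022)]{IS22}
S.~Ibrahimpur and C.~Swamy. A simple approximation algorithm for vector
scheduling and applications to stochastic min-norm load balancing.
In \emph{SOSA}, 2022.

\bibitem[Kleinberg et~al.(2000)]{KRT00}
J.~Kleinberg, Y.~Rabani and \'E.~Tardos. Allocating bandwidth for bursty
connections. \emph{SIAM Journal on Computing}, 30, 2000.

\bibitem[Le~Cam(1960)]{LeCam60}
L.~Le~Cam. An approximation theorem for the Poisson binomial distribution.
\emph{Pacific Journal of Mathematics}, 10, 1960.

\bibitem[Lenstra et~al.(1990)]{LST90}
J.~K. Lenstra, D.~Shmoys and \'E.~Tardos. Approximation algorithms for
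scheduling unrelated parallel machines.
\emph{Mathematical Programming}, 46, 1990.

\bibitem[Li and Yuan(2013)]{LY13}
J.~Li and W.~Yuan. Stochastic combinatorial optimization via Poisson
approximation. In \emph{STOC}, 2013. arXiv:1211.1149.

\bibitem[Marshall et~al.(2011)]{MOA11}
A.~Marshall, I.~Olkin and B.~Arnold. \emph{Inequalities: Theory of
Majorization and Its Applications}. Springer, second edition, 2011.

\bibitem[Molinaro(2019)]{Mol19}
M.~Molinaro. Stochastic $\ell_p$ load balancing and moment problems via the
$L$-function method. In \emph{SODA}, 2019.

\end{thebibliography}

\appendix

\section{Deferred proofs}

\subsection{Proof of Lemma~\ref{lem:template}}\label{app:template}

Put
\[
\delta=\alpha^5,\quad\gamma=\alpha^7,\quad B=\alpha^{-20},\quad
\xi=\alpha^{24},\quad\eta_0=\alpha^{24}\eta,\quad
W=\lceil\alpha^{-2}\log_2(1/\eta_0)\rceil.
\]
The \emph{cells} are the intervals $[0,\eta_0]$ and
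$(\eta_0(1+\xi)^{i-1},\eta_0(1+\xi)^i]$, $i\ge1$, that meet $[0,1/\delta]$.
If $z,z'$ lie in the closure of one cell, then $z'\le(1+\xi)z+\eta_0$.

The following notation refers to one view at a time.
Let $v_k=\delta(1+\alpha)^k$ for $k\in[K]$, where $K\le\alpha^{-2}/2$ is the
least index with $v_K\ge1$. Obtain $u_j$ from $(X_j\mn s)/M$ by rounding every
value above $\delta$ up to the nearest $v_k$. We call these values
\emph{large} and the others \emph{small}. Put $p_{jk}=\P(u_j=v_k)$ and
$p_j=\sum_kp_{jk}$.

If $p_j<1$, let $Z_j$ have the law of $u_j$ conditioned on being small, and put
\[
\beta_j(\lambda)=\lambda^{-1}\log\E\ee^{\lambda Z_j},\qquad
\beta_j(0)=\E Z_j.
\]
This function is nondecreasing, with values in $[0,\delta]$.
For $w\in\{0,\dots,W\}$, compute rationals $\hat\beta_j(w)\in[0,\delta]$ within
$\alpha/n$ of $\beta_j(\alpha w)$. By taking running maxima, make them
nondecreasing in $w$.

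\paragraph{The templates.}
A template is specified by the following choices.
\begin{enumerate}
\item Choose $h\le\alpha^{-23}$. For each slot and each view, choose a cell for
each of the numbers $p_{jk}$, $k\in[K]$, and $\P(u_j>x)$,
$x\in\{0,\xi,2\xi,\dots,1\}$. The slot consists of the jobs $j$ whose numbers
lie in the chosen cells.
\item In each view, let $\theta_k$ be the right endpoint of the $B$th highest
of the $h$ cells chosen for $p_{jk}$. If $h<B$, let $\theta_k=\eta_0$.
The set $J_0$ consists of the jobs with $p_j\le\gamma$ and
$p_{jk}\le\theta_k$ for all $k$, in every view.
\item For each view and each $k$, choose a cell, and require
$\sum_jp_{jk}y_j$ to lie in its closure.
\item For each view, choose a nondecreasing
$\rho:\{0,\dots,W\}\to\{0,\dots,1/\alpha\}$, and require
\[
\alpha\rho(w)\le\sum_j\hat\beta_j(w)y_j\le\alpha(\rho(w)+1),
\]
omitting the upper bound when $\rho(w)=1/\alpha$. Impose this only at the
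endpoints of the maximal intervals on which $\rho$ is constant.
By monotonicity, it then holds for all $w$.
\end{enumerate}
There are at most $\alpha^{-1}(K+2/\alpha+2)\le d$ constraints.
We choose at most $2\alpha^{-48}$ cells, each in at most
$(\alpha^{-1}\log(1/\eta))^{26}$ ways, and each $\rho$ in at most
$(W+2)^{1/\alpha}$ ways. This gives the stated count and running time.

\paragraph{Proof of (a).}
If $|S|\le B$, let $G=S$. Otherwise, for each view and each $k$, select the $B$
jobs of $S$ with the largest $p_{jk}$, and let $G$ be the set of all selected
jobs. Give each job of $G$ a slot with its own cells, and put
$R=S\setminus G$.

In each view, $\sum_{j\in S}p_j\le\E U_S/\delta\le1/\delta$. A job $j\in R$
satisfies $p_{jk}\le\theta_k$ and $p_{jk}\le B^{-1}\sum_{j'\in S}p_{j'k}$.
Hence $p_j\le1/(\delta B)\le\gamma$, and $R\subseteq J_0$.
Choose the cells in item~3 and the functions in item~4 according to the values
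of the linear forms at $\one_R$.

\paragraph{Proof of (b).}
Fix a view. Write $S=G\cup R$ and $S'=G'\cup R'$, where $G,G'$ occupy the
slots. All sums below have independent terms, and only their laws matter.
For nonnegative variables, write $U\preceq_{a,b}U'$ if
\[
\P(U>x)\le\ee^a\,\P(U'>x-a)+b\qquad\text{for all }x\le1.
\]
This relation survives the addition of an independent nonnegative variable to
both sides. When such relations are composed, the parameters $a$ add up, and
so do the parameters $b$, up to the factor $\exp(\sum a)$.

\medskip\noindent\emph{Step 1: the slots.}
Jobs $j,j'$ in the same slot satisfy $u_{j'}\preceq_{\xi,\eta_0}u_j$, as one
sees by rounding $x$ down to a multiple of $\xi$. Since $h\xi\le\alpha$,
\begin{equation}\label{eq:slots}
\sum_{j\in G'}u_j\preceq_{\alpha,\,2h\eta_0}\sum_{j\in G}u_j.
\end{equation}

\noindent\emph{Step 2: the small values.}
Let $Z_R=\sum_{j\in R}Z_j$ and $\beta_R=\sum_{j\in R}\beta_j$. We show that
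\begin{equation}\label{eq:small}
Z_{R'}\preceq_{7\alpha,\,\eta_0}Z_R.
\end{equation}
If $y$ witnesses that $S$ nearly fits, then $\sum_j\hat\beta_j(w)y_j$ is within
$\alpha+4d\delta\le2\alpha$ of $\beta_R(\alpha w)$. The same holds for $S'$.
By item~4,
\begin{equation}\label{eq:beta}
\beta_R(\alpha w)<1-2\alpha\quad\Longrightarrow\quad
\beta_{R'}(\alpha w)\le\beta_R(\alpha w)+5\alpha.
\end{equation}
Fix $x\le1$ and put $z=x-6\alpha$. If $z\le0$, there is nothing to prove.
A sum of independent $[0,\delta]$-valued variables with mean $z$ has variance
at most $\delta$. By Chebyshev's inequality, it lies in $(z-\alpha,z+\alpha)$
with probability at least $1-\alpha^3$.
Let $\Lambda(\lambda)=\log\E\ee^{\lambda Z_R}$, and note that
$\beta_R\le\Lambda'$ by convexity. There are three cases.

If $\E Z_R\ge z$, apply the Chebyshev bound to $zZ_R/\E Z_R$.
This gives $\P(Z_R>z-\alpha)\ge1-\alpha^3$, which suffices.

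If $\Lambda'(\alpha W)<z$, then \eqref{eq:beta} gives
$\beta_{R'}(\alpha W)\le x-\alpha$. By Chernoff's inequality,
$\P(Z_{R'}>x)\le\ee^{-\alpha^2W}\le\eta_0$.

Otherwise $\Lambda'(\lambda)=z$ for some $\lambda\in(0,\alpha W]$.
Put $b=z+\alpha-\beta_R(\lambda)\in[0,1]$. Under the measure with density
$\ee^{\lambda Z_R-\Lambda(\lambda)}$, the summands remain independent and
$Z_R$ has mean $z$. Hence
\[
\P(Z_R>z-\alpha)\ge(1-\alpha^3)\,\ee^{\Lambda(\lambda)-\lambda(z+\alpha)}
=(1-\alpha^3)\,\ee^{-\lambda b}.
\]
Chernoff's inequality at $\lambda'=\alpha\lfloor\lambda/\alpha\rfloor$,
together with \eqref{eq:beta}, gives
$\P(Z_{R'}>x)\le\ee^{-\lambda'b}\le\ee^{\alpha}\ee^{-\lambda b}$.
This proves \eqref{eq:small}.

\medskip\noindent\emph{Step 3: Poisson domination for $S'$.}
Form $G^+$ by adding to $G$ a further $B$ artificial jobs. Each of them takes
every value $v_k$ with probability $\eta_0$, and is zero otherwise.
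For every $k$ there is a set $G_k\subseteq G^+$ of $B$ jobs with
$p_{jk}\ge\theta_k/2$: use the artificial jobs if $\theta_k=\eta_0$, and slot
jobs otherwise. For $j\in G^+\cup R$, define
\[
q_{jk}=\begin{cases}(1+3\gamma)p_{jk},&j\in R,\\
\gamma\theta_k/2,&j\in G_k,\\0,&\text{otherwise},\end{cases}
\qquad\quad\nu_k=\sum_jq_{jk}.
\]
Consider a Poisson process on the time interval $[0,1]$, in which points of
\emph{label} $j$ and \emph{size} $v_k$ arrive at rate $q_{jk}$.
Let $\Pi$ be the sum of the sizes of its points.

By item~3 and $\eta_0\le\theta_k$, we have
$\sum_{R'}p_{jk}\le(1+\xi)\sum_Rp_{jk}+10d\theta_k$.
Since $\gamma B/2\ge11d$, it follows that
$\sum_{R'}p_{jk}/(1-\gamma)\le\nu_k$.

For $j\in R'$, a Poisson process with rates $p_{jk}/(1-\gamma)$ is nonempty
with probability at least $p_j$, because $p_j/(1-\gamma)\ge-\log(1-p_j)$.
Its first point has the law of $u_j$ conditioned on being large.
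So $u_j$ is stochastically dominated by $Z_j$ plus the sum of that process.
Summing over $j$,
\begin{equation}\label{eq:dom}
\sum_{j\in R'}u_j\preceq_{0,0}Z_{R'}+\Pi.
\end{equation}
Put $a_j=u_j$ for $j\in G^+$ and $a_j=Z_j$ for $j\in R$, and let
$\tilde U=\sum_ja_j+\Pi$. By \eqref{eq:slots}, \eqref{eq:small} and
\eqref{eq:dom},
\begin{equation}\label{eq:half}
U_{S'}\preceq_{8\alpha,\,3(h+1)\eta_0}\tilde U.
\end{equation}

\noindent\emph{Step 4: returning the points to the jobs of $S$.}
Let $u_j^*$ be the size of the first point with label $j$, or $a_j$ if there is
no such point. The $u_j^*$ are independent; call their sum $U^*$.

Put $Q=1/\delta$. Condition on all the $a_j$, and on the times and sizes of the
points. This determines $\tilde U$. The labels are then independent, and each
takes any given value with probability at most $4/(\gamma B)=4\alpha^{13}$.
Let $I$ index the $Q/\alpha$ largest of the $a_j$. With conditional
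probability at least $1-Q(Q+Q/\alpha)\,4\alpha^{13}\ge1-\alpha$, the first $Q$
points (all points, if there are fewer) have distinct labels outside $I$.

Suppose that this happens. If there are at least $Q$ points, then
$U^*>Q\delta=1$. Otherwise $\tilde U-U^*$ is a sum of fewer than $Q$ of the
$a_j$ with $j\notin I$. It is therefore at most
$\alpha\sum_{j\in I}a_j\le\alpha U^*$. In both cases, $\tilde U>x$ with
$x\le1$ implies $U^*>x-\alpha$. Hence
\begin{equation}\label{eq:couple}
\tilde U\preceq_{2\alpha,0}U^*.
\end{equation}

\noindent\emph{Step 5: a change of measure.}
For a large value $v$, we have $\P(u_j^*=v)\le(1+3\gamma)\P(u_j=v)$.
For a small value $v$, we have $\P(u_j^*=v)\le\P(u_j=v)$; when $j\in R$, this
is because $\ee^{-(1+3\gamma)p_j}\le1-p_j$.

Reveal the summands in a fixed order. For $0\le x\le1$, the event that their
sum exceeds $x$ is a disjoint union over the sequences of values seen up to
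the first crossing of $x$. Each such sequence contains at most $Q$ large
values. Since $(1+3\gamma)^Q\le\ee^\alpha$,
\[
\P(U^*>x)\le\ee^\alpha\,\P\Big(\sum_{j\in G^+\cup R}u_j>x\Big).
\]
The artificial jobs all vanish except with probability at most $BK\eta_0$.
Also, $\sum_{j\in S}u_j\le(1+\alpha)U_S$. Therefore
$U^*\preceq_{2\alpha,\,2BK\eta_0}U_S$. Composing this with \eqref{eq:half} and
\eqref{eq:couple} gives $U_{S'}\preceq_{12\alpha,\eta}U_S$.
\qed

\subsection{Proof of Lemma~\ref{lem:poly}}\label{app:poly}

Put $\alpha=\ell^{-2}$ and $\eta=2^{-2^{\ell+1}}$. Since $\ell\ge\zeta^{-2}$,
we have $12\alpha\le\zeta^3$ and $\eta\le\zeta^3$.

\paragraph{Views and representatives.}
Choose a power of two $\mu\in[\eta,1]$. Call a threshold \emph{low} if it is
less than $\alpha^{25}\mu$. Choose a set $\cS$ of fewer than $\ell^2$
thresholds, none of them low, that includes all thresholds in
$[\alpha^{25}\mu,\mu/\zeta^2]$. For $s\in\cS$ take the view
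\[
x\mapsto\frac{x\mn(1-\zeta)s}{M_s},\qquad M_s=\frac{s\mx\mu}{\zeta}.
\]
Take also the view $x\mapsto(x\mn T)/T$. Apply Lemma~\ref{lem:template} with
additive error $\eta^2$, and choose one of its templates $c$.
Each polytope will come from a triple $(\mu,\cS,c)$. There are at most
$3^\ell$ thresholds that are not low, so there are at most
$\exp(\ell^{102})$ triples.

Discard the triple if $c$ has no filling $\varphi\le\one_{[n]}$.
Otherwise apply Lemma~\ref{lem:round} to $\varphi$ and $\one_{[n]}-\varphi$,
regarding the latter as a filling of a template with $J_0=[n]$, no slots and no
constraints. This gives a set $S_c$ that nearly fits $c$.
Discard the triple unless
\begin{equation}\label{eq:test}
\P(V_{S_c}^s>M_s/2)\le4\zeta\qquad\text{for all }s\in\cS.
\end{equation}
Define $\chi_P=\chi_{S_c}$. The last view controls $\P(Y_S>x)$ for $x<T$, and
$\chi_S(t)=\int_0^t\P(Y_S>x)\,\mathrm dx$. So every $S$ that nearly fits $c$
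satisfies
\begin{equation}\label{eq:chi}
\nrm{\chi_S-\chi_P}_\infty\le C\zeta^3T\le\zeta.
\end{equation}

\paragraph{Bounds on $e_S$.}
We define bounds $e^-(t)$ and $e^+(t)$ in three ranges.

First let $s\in\cS$. Write $M=M_s$, $\Delta=\zeta^3M$ and
$G_S(x)=\E\pl{V_S^s-x}$, so that $e_S(s)=G_S(s)$.
Let $S,S'$ nearly fit $c$. By \eqref{eq:test} and
Lemma~\ref{lem:template}(b), $\P(V_{S'}^s>2M/3)\le5\zeta$.
The summands of $V_{S'}^s$ are at most $M/12$, so Lemma~\ref{lem:stop} gives
$G_{S'}(M)\le5\zeta G_{S'}(M/4)$. For $|x|\le M/4$ it follows that
$(1-5\zeta)G_{S'}(x)\le\int_x^M\P(V_{S'}^s>z)\,\mathrm dz$.
Using Lemma~\ref{lem:template}(b) under the integral,
\begin{equation}\label{eq:G}
G_{S'}(x)\le(1+6\zeta)G_S(x-\Delta)+2M\eta^2,\qquad|x|\le M/4.
\end{equation}
Thus every $S$ that nearly fits $c$ has $e^-(s)\le e_S(s)\le e^+(s)$, where
\[
e^\pm(s)=(1\pm6\zeta)\,G_{S_c}(s\mp\Delta)\pm2M\eta^2.
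\]

Next let $t\in\cT$ be neither low nor in $\cS$. Then $\cS$ contains a smaller
threshold. Put
\[
e^-(t)=0,\qquad e^+(t)=\min_{s\in\cS,\ s\le t}\frac ts\,e^+(s).
\]
These bounds hold for the same sets $S$, because
$e_S(t)/t=\E\big[\sum_{j\in S}\big((X_j/t)\mn(1-\zeta)\big)-1\big]_+$
is nonincreasing in $t$.

For low $t\in\cT$, the bounds depend on a filling $\varphi$.
Let $a^t_j=\E(X_j\mn(1-\zeta)t)$, and put
\[
e^\pm(t)=\langle a^t,\varphi\rangle\pm2\zeta\mu.
\]
Since $\E V_S^t=\langle a^t,\one_S\rangle$, every job set $S$ satisfies
\begin{equation}\label{eq:low}
|e_S(t)-\langle a^t,\one_S\rangle|\le t.
\end{equation}

The polytope $P$ consists of all $(\varphi,E^-,E^+)$ such that $\varphi$ is a
filling of $c$, $\sum_j\varphi_j\E X_j\le\mu$, and
\[
-2\le E^-(t)\le e^-(t)+\sqrt\eta,\qquad
e^+(t)-\sqrt\eta\le E^+(t)\le2,\qquad t\in\cT.
\]
All these data can be computed in the stated time, by the normalization in
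Section~\ref{sec:list}.

\paragraph{Proof of (b).}
Fix a machine $i$, and use the parameters of $P_i$. The function
$t\mapsto\langle a^t,\varphi_i\rangle$ is nondecreasing, with values in
$[0,\mu]$. Split the low thresholds of $\cT$ into at most $1/\zeta+1$
consecutive groups, on each of which it varies by at most $\zeta\mu$.
Apply Lemma~\ref{lem:round}, giving machine $i$ the vectors $a^t$ at the ends
of its groups. There are at most $2/\zeta+2\le d$ of them.

The resulting $S_i$ nearly fits its template. This gives \eqref{eq:chi}, and
$e^-(t)\le e_{S_i}(t)\le e^+(t)$ when $t$ is not low. For low $t$ we have
$\nrm{a^t}_\infty\le t<\alpha^{25}\mu$. Monotonicity within each group and
\eqref{eq:low} give
\[
|e_{S_i}(t)-\langle a^t,\varphi_i\rangle|
\le\zeta\mu+(h+4d+1)\alpha^{25}\mu\le2\zeta\mu.
\]
So $e^-\le e_{S_i}\le e^+$ on all of $\cT$. As $\sqrt\eta=2^{-2^\ell}$, this
proves (b).

\paragraph{Proof of (a).}
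Let $\mu$ be the least power of two with $\mu\ge\E Y_S\mx\eta$.
Since $\omega_S(t)\ge\E Y_S-t$,
\begin{equation}\label{eq:mu}
\mu\le4(\omega_S(t)+\eta)\qquad\text{for }t\le\mu/4.
\end{equation}
For $0\le r\le2\ell$, define
\[
\pi_r=\zeta^{2(3/2)^r},\qquad
\tau_r=\min\{x\ge\mu:\P(Y_S>x)\le\pi_r\}.
\]
Then $\pi_{2\ell}\le\eta$, and $\tau_0\le\mu/\zeta^2$ by Markov's inequality.
Let $\cS$ consist of the thresholds in
\[
[\alpha^{25}\mu,\ \mu/\zeta^2]\ \cup\
\bigcup_{r=0}^{2\ell}[\tau_r,\ 8\tau_r/\zeta].
\]
Their number is $O(\eps^{-1}\ell\log(1/\zeta))<\ell^2$.
By Lemma~\ref{lem:template}(a), $S$ fits some template $c$ for these views.
The triple passes \eqref{eq:test}, by Lemma~\ref{lem:template}(b) and the
bound $\P(V_S^s>M_s/3)\le3\zeta$. In view of \eqref{eq:chi}, it remains to
show that, with $\varphi=\one_S$,
\begin{equation}\label{eq:width}
|e^\pm(t)-e_S(t)|\le C_0(\zeta\omega_S(t)+\eta),\qquad t\in\cT.
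\end{equation}
Indeed, $C_0\eta\le\sqrt\eta$ and $e_S\le\omega_S\le1$, so \eqref{eq:width}
implies $w_S\in P$.

For low $t$, \eqref{eq:width} follows from \eqref{eq:low} and \eqref{eq:mu}.

For $s\in\cS$, apply \eqref{eq:G} to $S$ and $S_c$, in both orders:
\begin{equation}\label{eq:twice}
\begin{aligned}
e^+(s)&\le(1+13\zeta)G_S(s-2\Delta)+5M\eta^2,\\
e^-(s)&\ge(1-13\zeta)G_S(s+2\Delta)-5M\eta^2.
\end{aligned}
\end{equation}
Here $M\eta^2\le T\eta^2/\zeta\le\eta$ and $G_S(s)\le\omega_S(s)$. Also,
\[
G_S(s-2\Delta)-G_S(s+2\Delta)\le4\Delta\,\P(Y_S>s-2\Delta).
\]
If $s\ge\mu/4$, then $\Delta\le4\zeta^2s$, and the right side is at most
$\zeta\omega_S(s)$. If $s<\mu/4$, it is at most
$4\zeta^2\mu\le\zeta(\omega_S(s)+\eta)$, by \eqref{eq:mu}.
This proves \eqref{eq:width} on $\cS$.

Finally, let $t$ be neither low nor in $\cS$. Then $t>\tau_0$.
Take the largest $r\le2\ell$ with $\tau_r\le t$. We have $t>8\tau_r/\zeta$, so
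$\cS$ contains some $s\in[4\tau_r/\zeta,t]$. For this $s$, $M=s/\zeta$ and
$2\Delta\le\zeta s/2$. Write
\[
(1-\zeta/2)s=\zeta s/4+(1-\zeta)s+\zeta s/4.
\]
The first inequality of Lemma~\ref{lem:stop} gives
\[
\P\big(V_S^s>(1-\zeta/2)s\big)\le\P(Y_S>\zeta s/4)^2\le\pi_r^2.
\]
The second, with $y=-b$, then gives
$G_S(s-2\Delta)\le\pi_r^2(s+\E Y_S)\le2s\pi_r^2$. By \eqref{eq:twice},
\[
0=e^-(t)\le e_S(t)\le e^+(t)\le3t\pi_r^2+5t\eta^2/\zeta\le3t\pi_r^2+5\eta.
\]
If $r=2\ell$, then $t\pi_r^2\le\eta$. Otherwise $\mu\le t<\tau_{r+1}$, so
$\P(Y_S>t)>\pi_r^{3/2}$, and
\[
t\pi_r^2\le\sqrt{\pi_r}\;t\,\P(Y_S>t)\le\zeta\omega_S(t).
\]
This proves \eqref{eq:width} in the last case.
\qed

\section{Auxiliary results}

\subsection{Rounding fillings}

\begin{lemma}\label{lem:round}
Let $\varphi_1,\dots,\varphi_m$ be fillings of templates with parameters
$(h_i,d_i)$, and suppose that $\sum_i\varphi_i=\one_{[n]}$. For each $i$, let
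at most $d_i$ nonnegative vectors $a\in\R^n$ be given. One can find in
polynomial time an assignment in which each $S_i$ nearly fits its template and
satisfies
\[
|\langle a,\one_{S_i}-\varphi_i\rangle|\le(h_i+4d_i)\nrm{a}_\infty
\]
for each vector $a$ given for $i$.
\end{lemma}

\begin{proof}
Write $\varphi_i=y_i+\sum_bz_{ib}$, and treat the entries of the $y_i$ and
$z_{ib}$ as variables in $[0,1]$. Require each job and each slot to have total
$1$. For each \emph{active} machine, impose its template constraints, and
require each $\langle a,y_i\rangle$ to keep its initial value. These
constraints involve at most $2d_i$ linear forms. Initially all machines are
active.

Move to a vertex and freeze the integral variables. We claim that some active
machine has at most $4d_i$ unfrozen entries in $y_i$. Suppose not, and let
$\nu$ be the number of unfrozen variables. They are determined by $\nu$
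independent tight constraints. A job or slot equation that involves an
unfrozen variable involves at least two. So the jobs supply at most $\nu/2$
constraints. Each variable belongs to at most one slot or active machine, so
these together supply fewer than $\nu/2$. This is a contradiction.

Deactivate such a machine and repeat. When none is active, the constraint
matrix is a submatrix of the incidence matrix of a bipartite graph. It is
totally unimodular, so any vertex is integral. After its deactivation, $y_i$
changes in at most $4d_i$ entries. Each slot changes
$\langle a,\varphi_i\rangle$ by at most $\nrm{a}_\infty$.
Both conclusions follow.
\end{proof}

\subsection{Symmetric norms}

\begin{lemma}\label{lem:norms}
Let $f$ be a normalized monotone symmetric norm, and let $Y$ have independent,
nonnegative, integrable coordinates.
\begin{enumerate}
\item[\textup{(a)}] If $y,y'\ge0$, $b\ge0$ and
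$\sum_i\pl{y'_i-t}\le\sum_i\pl{y_i-t}+b$ for all $t>0$, then
$f(y')\le f(y)+b$.
\item[\textup{(b)}] For $t>0$ and $p=\P(\nrm{Y}_\infty\le t)$,
\[
p\,\big(\E f(Y\mn t)+\Phi_Y(t)\big)\le\E f(Y)\le\E f(Y\mn t)+\Phi_Y(t).
\]
\item[\textup{(c)}] If all $Y_i\le T$, then
$(\E f(Y)^2)^{1/2}\le\E f(Y)+T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The sum of the $r$ largest entries of $y$ is
$\inf_{t>0}(rt+\sum_i\pl{y_i-t})$. Let $y''$ be $y$ with $b$ added to its
largest entry. Then each such sum for $y'$ is at most the corresponding sum for
$y''$; that is, $y'$ is weakly majorized by $y''$. Convex, symmetric,
nondecreasing functions preserve this order \citep[Chapter~3]{MOA11}.
Hence $f(y')\le f(y'')\le f(y)+b$.

(b) The upper bound is the triangle inequality. For the lower bound, assume
$p>0$, and obtain $Y^\circ$ from $Y$ by replacing the entries above $t$ by
zero. Given $A=\{\nrm{Y}_\infty\le t\}$, the $Y_i$ are independent and
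stochastically dominate the $Y_i^\circ$. So $\E[f(Y);A]\ge p\,\E f(Y^\circ)$.
Considering the events on which exactly one coordinate exceeds $t$,
\[
\E[f(Y);A^c]\ge p\sum_i\E[Y_i;Y_i>t]
=p\Big(\Phi_Y(t)+t\sum_i\P(Y_i>t)\Big).
\]
Add the two bounds, and use
$\E f(Y\mn t)\le\E f(Y^\circ)+t\sum_i\P(Y_i>t)$.

(c) Let $D_i\in[0,T]$ be the decrease in $f(Y)$ when $Y_i$ is replaced by
zero. If $a$ is a subgradient of $f$ at $Y$, then $D_i\le a_iY_i$ and
$\langle a,Y\rangle=f(Y)$, so $\sum_iD_i\le f(Y)$. Since $f(Y)-D_i$ does not
depend on $Y_i$, the Efron--Stein inequality \citep[Theorem~3.1]{BLM13} gives
$\operatorname{Var}f(Y)\le\sum_i\E D_i^2\le T\,\E f(Y)$.
\end{proof}

\subsection{Maximal inequalities}

The first inequality is the nonnegative case of an argument of \citet{HJ74}.

\begin{lemma}\label{lem:stop}
Let $V$ be a finite sum of independent $[0,b]$-valued variables.
For $x\ge0$ and $y\ge-b$,
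\begin{align*}
\P(V>x+b+y)&\le\P(V>x)\,\P(V>y),\\
\E\pl{V-x-b-y}&\le\P(V>x)\,\E\pl{V-y}.
\end{align*}
\end{lemma}

\begin{proof}
If $V>x+b+y$, the partial sums exceed $x$ at some first index, where they are
at most $x+b$. The remaining summands must then sum to more than $y$.
They are independent of the earlier ones, and their sum is stochastically
dominated by $V$. This proves the first inequality. Integrating it over
$[y,\infty)$ gives the second.
\end{proof}

The second is a union bound with failure probabilities allotted by rank, as in
the maximal inequalities of \citet{CK23}.

\begin{lemma}\label{lem:maximal}
Let $Z_1,\dots,Z_m$ be independent and $[0,u]$-valued, and put
$\Psi(t)=\sum_i\pl{Z_i-t}$. For small $\eps$, with probability at least
$1-\eps^5$,
\[
|\Psi(t)-\E\Psi(t)|\le\eps\,\E\Psi(t)+2\eps^{-3}u
\qquad\text{for all }t\ge0.
\]
\end{lemma}

\begin{proof}
Assume $u=1$ and put $D=\eps^{-3}$. For integers $j\ge D$, let $s_j$ be the
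least $t\ge0$ with $\E\Psi(t)\le j$. By continuity,
$\E\Psi(s_j)=j\mn\E\Psi(0)$. Bernstein's inequality gives
\[
\sum_{j\ge D}\P\big(|\Psi(s_j)-\E\Psi(s_j)|>\eps j\big)
\le\sum_{j\ge D}2\ee^{-\eps^2j/3}\le\eps^5.
\]
Suppose that none of these events occurs. If $\E\Psi(t)\le D$, then
$0\le\Psi(t)\le\Psi(s_D)\le2D$. Otherwise $j<\E\Psi(t)\le j+1$ for some
$j\ge D$. Then $s_{j+1}\le t<s_j$, and
$(1-\eps)j\le\Psi(t)\le(1+\eps)(j+1)$. The claim follows in both cases.
\end{proof}

\end{document}
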